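\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Cd}{\mathbb C^d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Monge-Amp\`ere equations on domains of finite type]{Interior regularity of degenerate complex Monge-Amp\`ere equations on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Let $D\subset\Cd$ ($d\ge2$) be a smoothly bounded pseudoconvex domain of finite type. We study the plurisubharmonic solution of
\begin{equation*}
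\left\{\begin{array}{rcll}
\det(u_{z^j\bar z^k})&=&f^d&\text{in }D\\
u&=&g&\text{on }\partial D,
\end{array}\right.
\end{equation*}
where $g\in C^{1,1}(\partial D)$ and $0\le f\in C^{1,1}(\bar D)$. We prove that $u\in C^{1,1}_{loc}(D)$ if $d=2$. The same holds in every dimension for the homogeneous equation, and more generally when $f$ vanishes near $\partial D$.

We also prove, in every dimension, that the pluricomplex Green function of $D$ is locally $C^{1,1}$ away from its pole, with the optimal bound for its second derivatives at the pole.

Both results follow from a uniform estimate for a Riemann-Hilbert problem along conformal martingales, which replaces the explicit barriers of the strictly pseudoconvex theory.
\end{abstract}

\maketitle

\section{Introduction}

Our first subject is the Dirichlet problem
\begin{equation}\label{CMA}\tag{\bf Complex M-A}
\left\{\begin{array}{rcll}
\det(u_{z^j\bar z^k})&=&f^d&\text{in }D\qquad\qquad\\
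u&=&g&\text{on }\partial D,
\end{array}\right.
\end{equation}
where $D\subset\Cd$ is bounded, $f\ge0$, and $u\in C(\bar D)$ is plurisubharmonic and solves the equation in the sense of Bedford and Taylor. On strictly pseudoconvex domains the second derivatives of $u$ are well understood.
\begin{itemize}
\item In \cite{BT}, Bedford and Taylor solved the problem, and used the automorphisms of the ball to obtain interior $C^{1,1}$-regularity there.
\item In \cite{CKNS}, Caffarelli, Kohn, Nirenberg and Spruck obtained $u\in C^\infty(\bar D)$ for smooth data with $f>0$.
\item In \cite{Kr}, Krylov obtained $u\in C^{1,1}(\bar D)$ for $f\in C^{1,1}$, when $\partial D$ and $g$ are of class $C^{3,1}$.
\item In \cite{Zh}, Zhou extended the interior theorem of Bedford and Taylor, for $f,g\in C^{1,1}$, to all strictly pseudoconvex domains of class $C^3$.
\end{itemize}
Much less is known when the Levi form degenerates.
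\begin{itemize}
\item By the work of Catlin \cite{Ca2}, Sibony \cite{Si} and B\l ocki \cite[Theorem 4.1]{B1}, the problem is uniquely solvable for all continuous data on pseudoconvex domains of finite type.
\item In \cite{Co} and \cite{Li}, Coman and Li proved H\"older continuity under finite type hypotheses, with an exponent that deteriorates as the type grows.
\item In \cite{B2}, B\l ocki proved interior smoothness on convex domains for $g=0$ and smooth, positive, Lipschitz $f$. Recent interior estimates such as \cite{HS} also concern non-degenerate equations.
\item In \cite{BM}, Bharali and Masanta showed that a boundary point of type $2k$ rules out global H\"older exponents above $1/k$, even for smooth data.
\end{itemize}

For example, on $\{|z^1|^2+|z^2|^{2k}<1\}$ the solution with $f=0$ and $g=-|z^2|^2$ is $-(1-|z^1|^2)^{1/k}$. Its gradient is unbounded, so one cannot proceed by estimating derivatives on the boundary and applying the maximum principle. The question is whether the degenerate equation carries this loss of regularity into the interior. Our answer, for a pseudoconvex domain $D$ with $C^\infty$ boundary of finite type in the sense of D'Angelo, is the following (Theorem \ref{dirichlet}).
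\begin{itemize}
\item Let $g\in C^{1,1}(\partial D)$ and $0\le f\in C^{1,1}(\bar D)$. If $d\ge3$, assume that $f$ vanishes near $\partial D$. Then $u\in C^{1,1}_{loc}(D)$.
\end{itemize}
This covers every bounded pseudoconvex domain with real analytic boundary. It is optimal, since $C^2$-regularity fails for $f=0$ already in the ball \cite{GS}. To our knowledge, even the local Lipschitz continuity of $u$ was not known on these domains, including when $d=2$ and $f=0$. We do not know whether the extra assumption on $f$ is needed for $d\ge3$.

Our second subject is the pluricomplex Green function $G$ with pole at $w\in D$, which solves
\begin{equation}\label{Green}\tag{\bf Green}
\left\{\begin{array}{rcll}
\det(G_{z^j\bar z^k})&=&0&\text{in }D\setminus\{w\}\\
G&=&0&\text{on }\partial D\\
G&=&\log|z-w|+O(1)&\text{as }z\to w.
\end{array}\right.
\end{equation}
\begin{itemize}
\item In \cite{Le}, Lempert proved that $G$ is smooth off the pole on smooth strongly convex domains.
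\item In \cite{De}, Demailly proved its continuity on hyperconvex domains.
\item In \cite{Gu} and \cite{B3}, Guan and B\l ocki proved $C^{1,\alpha}$- and $C^{1,1}$-regularity, respectively, on smooth strictly pseudoconvex domains.
\end{itemize}
On domains of finite type, in every dimension, we prove the following (Theorem \ref{green}).
\begin{itemize}
\item $G\in C^{1,1}_{loc}(D\setminus\{w\})$, and its second derivatives are $O(|z-w|^{-2})$ near $w$.
\end{itemize}

We use Gaveau's control representation \cite{Ga} and Krylov's method of quasiderivatives \cite{Kr}, as in \cite{Zh}. One perturbs a nearly optimal diffusion, together with the probability measure, so that it still ends on the boundary. In \cite{Kr,Zh} the perturbation is an explicit function of the state, controlled by a barrier that needs a positive Levi form. We let it depend on the law of the whole diffusion and obtain it by duality. The obstruction to a uniform estimate is then a conformal martingale $(z,p)$ in the cotangent bundle which satisfies $p\,dz=0$ and ends on the conormal bundle of $\partial D$. We show that finite type excludes such martingales.

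Several ingredients have classical models. The martingale $p$ is an analogue of the dual map of a stationary disc in \cite{Le}. Weights with large Hessian are used as in Catlin's compactness estimate \cite{Ca2}. Lemma \ref{curv} is a form of the curvature computation of Cheng and Yau \cite{CY}. Step 2 of Lemma \ref{vanish} adapts a comparison argument from the regularity theory of analytic discs; see \cite{CCS}.

Section 2 constructs the perturbations. Sections 3 and 4 apply them to (\ref{CMA}) and (\ref{Green}).

We use the following notation. Vectors are columns, and $u_z=(u_{z^1},\dots,u_{z^d})$ is a row. For a matrix $A$, $A^*$ is the conjugate transpose and $|A|^2=\tr AA^*$. We put $z^\dagger=z^*/|z|^2$. Real directional derivatives are written $u_{(\xi)}=2\re(u_z\xi)$ and $u_{(\xi)(\xi)}$. Subscripts without parentheses are complex derivatives: $u_\xi=u_z\xi$, $u_{\xi\bar v}=u_{z^j\bar z^k}\xi^j\bar v^k$, and so on. Repeated indices are summed. Brackets $[\cdot,\cdot]$ of martingales are complex bilinear, and a continuous local martingale $X$ is \emph{conformal} if $[X^i,X^j]=0$ for all $i,j$. The standard results of stochastic calculus that we use can be found in \cite{RY}. Positive constants $N$ and $c$ may change from line to line.

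\section{A Riemann-Hilbert problem along conformal martingales}

\subsection{Statement of the theorem}
From now on $D=\{\psi>0\}$ is a bounded pseudoconvex domain of finite type, with $\psi\in C^\infty(\Cd)$ and $\psi_z\neq0$ on $\partial D=\{\psi=0\}$. We use three known facts.

\begin{itemize}
\item[(D1)] The function $\psi$ can be chosen so that $-\psi^\eta$ is strictly plurisubharmonic in $D$ for some $\eta\in(0,1)$. Hence $D_\delta=\{\psi>\delta\}$ is a smooth strictly pseudoconvex domain for small $\delta>0$.
\item[(D2)] For every $\Lambda$ there is $\phi\in C^\infty(\bar D)$ with $0\le\phi\le1$ and $\phi_{v\bar v}\ge\Lambda|v|^2$ on $\partial D$ for all $v\in\Cd$.
\item[(D3)] Every nonempty compact $Z\subset\partial D$ has a point $a$ near which $Z$ lies in a smooth submanifold $S\subset\partial D$ such that $-\psi_{v\bar v}(a)>0$ for all nonzero $v\in T_aS\cap iT_aS$.
\end{itemize}
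Here (D1) is the theorem of Diederich and Forn\ae ss \cite{DF}. Catlin \cite{Ca1,Ca2} proved that finite type implies (D2), which is his property (P); see also \cite{Za}. He did so by constructing compact sets $\partial D=S_0\supset\dots\supset S_m=\emptyset$ such that, near each $a\in S_k\setminus S_{k+1}$, the set $S_k$ lies in a submanifold as in (D3). To get (D3), take the largest $k$ with $Z\subset S_k$ and any $a\in Z\setminus S_{k+1}$. Finite type will be used only through (D2) and (D3).

Assume that $0\in D$. Fix any $\delta_0>0$ so small that $z\ne0$ and $\psi_z\neq0$ on $\{0\le\psi\le\delta_0\}$, and put
$$U=\{0\le\psi<\delta_0\}.$$
Let $W_t$ be a complex Wiener process in $\Cd$ with $[W^j,\bar W^k]_t=\delta^{jk}t$, and let $\cF_t$ be its completed filtration. We call
$$z_t=z_0+\int_0^t\sigma_s\,dW_s,$$
together with a stopping time $\tau$, a \emph{$\delta$-process} if $\sigma$ is progressively measurable with values in $\C^{d\times d}$ and
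$$|\sigma_t|=1_{t<\tau},\qquad z_0\in D_{\delta_0},\qquad z_t\in\bar D_\delta,\qquad z_\tau\in\partial D_\delta.$$
It\^o's formula for $|z|^2$ gives $E[(\tau-\theta)^+|\cF_\theta]\le(\operatorname{diam}D)^2$ for every stopping time $\theta$. So each moment of $\tau$ is bounded in terms of $D$. Integration by parts also gives
\begin{equation}\label{incr}
E\int_0^\tau X_t\,dt\le NEX_\tau
\end{equation}
for every continuous, nonnegative, increasing adapted process $X$.

Put $\chi_t=1_{\{t<\tau,\ z_t\in U\}}$. For progressively measurable $b$, write
$$\|b\|_{\cH^q}=\Big\|\Big(\int_0^\infty|b_t|^2dt\Big)^{1/2}\Big\|_{L^q}.$$

\begin{theorem}\label{RH}
For every $q\in(2,\infty)$ there are $\delta_1>0$ and $N$, depending only on $\psi,\delta_0,q$, with the following property. Let $z_t$ be a $\delta$-process with $0<\delta\le\delta_1$, and let $Y\in L^q(\cF_\tau)$ be real. Then there are progressively measurable $\beta^1,\dots,\beta^d\in\C^{d\times d}$ and $\pi\in\Cd$, vanishing where $\chi=0$, such that
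$$\|\beta\|_{\cH^q}+\|\pi\|_{\cH^q}\le N\|Y\|_{L^q}$$
and the matrix process
\begin{equation}\label{M}
M_t=\int_0^t\beta^k_s\,dW^k_s-\int_0^t\sigma_s\pi_sz_s^\dagger\,ds
\end{equation}
satisfies $\psi_{(M_\tau z_\tau)}(z_\tau)=Y$ almost surely.
\end{theorem}

\begin{remark}
The vector $M_tz_t$ will be the variation of $z_t$, and the drift in (\ref{M}) will be removed by a change of measure. The theorem prescribes the normal component of the variation at the exit point. What matters is that $N$ depends neither on the process nor on $\delta$.
\end{remark}

\subsection{Proof of Theorem \ref{RH}}
We bound the adjoint operator from below. Lemma \ref{fred} does this up to an interior term, and Lemmas \ref{curv}--\ref{compact} remove that term.

Let $r=q/(q-1)\in(1,2)$ and $\delta\le\delta_0/2$. The matrix $\nu(z)=2z\psi_z(z)$ is nonzero on $\bar U$ and satisfies $\psi_{(Mz)}=\re\tr(\nu M)$. For a bounded, real, $\cF_\tau$-measurable $\lambda$, the martingale representation theorem gives
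$$P_t:=E[\lambda\nu(z_\tau)|\cF_t]=P_0+\int_0^t(\gamma^k\,dW^k+\kappa^k\,d\bar W^k).$$
Put
$$\Gamma^2=|\gamma|^2+|\kappa|^2,\qquad J=\chi\big(|\kappa|^2+|z^\dagger P\sigma|^2\big),\qquad\Delta_t^2=\int_0^tJ\,ds.$$
If $\beta,\pi\in\cH^q$ vanish where $\chi=0$, It\^o's product rule yields
\begin{equation}\label{adj}
E\big[\lambda\psi_{(M_\tau z_\tau)}(z_\tau)\big]=\re E\int_0^\tau\chi\big(\tr(\kappa^k\beta^k)-z^\dagger P\sigma\pi\big)dt.
\end{equation}
Our goal is therefore the inequality
\begin{equation}\label{goal}
\|\lambda\|_{L^r}\le N\|\Delta_\tau\|_{L^r}.
\end{equation}

\begin{lemma}\label{fred}
There are a compact set $K$ with $D_{\delta_0}\subset K\subset D$ and a constant $N$, depending only on $\psi,\delta_0,r$, such that
$$E|P_\tau|^r\le N\Big(E\Delta_\tau^r+|P_0|^r+E\int_0^\tau1_K(z_t)|P_t|^rdt\Big).$$
\end{lemma}

\begin{proof}
Choose a smooth matrix function $n(z)$ on $\bar D$ with $|n|\le1$, equal to $\nu/|\nu|$ where $\psi\le\delta_0/2$ and to $0$ outside $U$. The real quadratic form
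$$Q(z,P)=|P|^2-\big(\re\tr(Pn(z)^*)\big)^2$$
satisfies $0\le Q(z,P)\le|P|^2$ and $Q(z,P)+Q(z,iP)\ge|P|^2$. Since $\lambda$ is real, $Q(z_\tau,P_\tau)=0$. For $\eps,\mu\in(0,1)$ and $\phi$ as in (D2), put
$$V=|P|^2+\Delta^2+\eps,\qquad F=(Q+\mu V)^{r/2}+\mu^{r/2}(e^{\phi(z)}-5)V^{r/2}.$$
We estimate the drift of $F$ for $t<\tau$.

With respect to real Wiener processes, the diffusion coefficients of $P$ are $(\gamma^k+\kappa^k)/\sqrt2$ and $i(\gamma^k-\kappa^k)/\sqrt2$. The sum of $Q(z,\cdot)$ over these is at least $|\gamma|^2/4-|\kappa|^2$, and it equals $\Gamma^2$ if $z\notin U$. So it is always at least $\Gamma^2/4-2J$.

By the Cauchy-Schwarz inequality, the second derivative of $(Q+\mu V)^{r/2}$ with respect to $P$ in a direction $v$ is at least $r(r-1)(2V)^{r/2-1}Q(z,v)$. The growth of $\Delta$ contributes a nonnegative term. Hence the first summand of $F$ has drift at least
$$V^{r/2-1}(c\Gamma^2-NJ)-N_\mu\big(V^{(r-1)/2}\Gamma+V^{r/2}\big),$$
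where $c$ and $N$ do not depend on $\mu$.

Let $L\phi=\sum_k\phi_{\sigma^k\bar\sigma^k}$, where $\sigma^k$ are the columns of $\sigma$. The drift of $e^\phi$ is $e^\phi(L\phi+|\phi_z\sigma|^2)$. The covariation of $e^\phi$ and $V^{r/2}$ has density at most $N|\phi_z\sigma|V^{(r-1)/2}\Gamma$ in absolute value. So the second summand has drift at least
$$\mu^{r/2}\big[e^\phi(L\phi)V^{r/2}-NV^{r/2-1}(\Gamma^2+J)\big],$$
with $N$ independent of $\phi$ and $\mu$.

Fix $\mu$ so small that $N\mu^{r/2}\le c/2$. The drift of $F$ is then at least
$$(\mu^{r/2}e^\phi L\phi-N_\mu)V^{r/2}-NV^{r/2-1}J.$$
By (D2) we can now choose $\phi$ so that the first coefficient is nonnegative outside a compact set $K\subset D$. We have
$$F_\tau\le-\mu^{r/2}|P_\tau|^r,\quad F_0\ge-4V_0^{r/2},\quad\int_0^\tau V^{r/2-1}J\,dt\le\frac2r(\Delta_\tau^2+\eps)^{r/2}.$$
Take expectations in It\^o's formula; this is justified because $P$ is bounded and $\tau,\Delta_\tau$ have all moments. Apply (\ref{incr}) to $\Delta^r$ and let $\eps\to0$.
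\end{proof}

\begin{lemma}\label{curv}
Let $\rho$ be smooth and strictly plurisubharmonic near a closed ball $\bar B$, with $\rho_z\ne0$ on $\bar B$. For $z\in B$ with $\rho(z)<0$ and a row vector $p\neq0$, put
$$\|\xi\|_z^2=\rho_{\xi\bar\xi}-\frac{|\rho_\xi|^2}{\rho},\qquad H(z,p)=\max_{\xi\ne0}\frac{|p\xi|^2}{\|\xi\|_z^2}.$$
There is a constant $N$ such that:
\begin{itemize}
\item[(a)] $H(z,p)\le N\big(|p-\alpha\rho_z|^2+|\alpha|^2|\rho|\big)$ for all $\alpha\in\C$;
\item[(b)] the complex Hessian of $\log H+N|z|^2$ at $(z,p)$ is nonnegative on all vectors $(v,\dot p)$ with $pv=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $H$ is the square of the dual Hermitian norm. It is smooth, with $H(z,p)\le N|p|^2$ and $H(z,\rho_z)\le|\rho|$. This gives (a).

For (b), let $\xi$ attain the maximum at $(z,p)$, and put $k=\rho_\xi(z)/\rho(z)$. The condition $pv=0$ says that $v$ is orthogonal to $\xi$ for $\|\cdot\|_z$, that is, $\rho_{\xi\bar v}=k\rho_{\bar v}$. Choose $w$ with $\rho_w=-\rho_{\xi v}$ and $|w|\le N|\xi||v|$. For small $\zeta\in\C$ set
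$$\xi'=kv+w,\qquad z(\zeta)=z+\zeta v,\qquad\xi(\zeta)=\xi+\zeta\xi',$$
$$y(\zeta)=\rho_z(z(\zeta))\,\xi(\zeta),\qquad b(\zeta)=\|\xi(\zeta)\|^2_{z(\zeta)}.$$
Our choices give $y(\zeta)-k\rho(z(\zeta))=O(|\zeta|^2)$. Therefore
$$-|y|^2/\rho=-2\re(\bar ky)+|k|^2\rho+O(|\zeta|^4),$$
and at $\zeta=0$,
\begin{align*}
b_{\zeta\bar\zeta}&=\rho_{\xi\bar\xi v\bar v}+2\re\rho_{\xi v\bar\xi'}+\rho_{\xi'\bar\xi'}-2\re\big(\bar k(\rho_{\xi v\bar v}+\rho_{\xi'\bar v})\big)+|k|^2\rho_{v\bar v}\\
&=\rho_{\xi\bar\xi v\bar v}+2\re\rho_{\xi v\bar w}+\rho_{w\bar w}\ \le\ Nb|v|^2.
\end{align*}
Thus $(\log b)_{\zeta\bar\zeta}(0)\le N|v|^2$. Finally,
$$\log H(z(\zeta),p+\zeta\dot p)\ge\log|(p+\zeta\dot p)\xi(\zeta)|^2-\log b(\zeta),$$
with equality at $\zeta=0$. The first term on the right is harmonic, so (b) follows.
\end{proof}

The next lemma is the main geometric step. Its probability space is arbitrary, with a filtration satisfying the usual conditions.

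\begin{lemma}\label{vanish}
Let $X=(z,P)$ be a continuous uniformly integrable martingale in $\bar D\times\C^{d\times d}$ with $\sum_i[X^i,\bar X^i]_t=t\wedge T$, where $T<\infty$ a.s. Suppose that:
\begin{itemize}
\item[(i)] $z$ is conformal, $z_0\in D$, $z_T\in\partial D$ and $P_T\in\C\,\nu(z_T)$;
\item[(ii)] $1_U(z)\,d[X^i,X^j]=0$ for all $i,j$, and $1_U(z)\,z^\dagger P\,dz=0$.
\end{itemize}
Then $P_0=0$ a.s.
\end{lemma}

\begin{proof}
\emph{Step 1: Preliminaries.} Pseudoconvexity and the smoothness of $\psi$ give $\psi_{v\bar v}\le N(|\psi_v||v|+\psi|v|^2)$ on $\bar D$. For $0<\alpha<1$ and $\eps\ge0$, the chain rule and Young's inequality then give
\begin{align}
\big((\psi+\eps)^\alpha\big)_{v\bar v}&\le N_\alpha(\psi+\eps)^\alpha|v|^2&&\text{where }\psi+\eps>0,\label{ps1}\\
(\psi-\psi^{3/2})_{v\bar v}&\le N\psi^{1/2}|v|^2&&\text{where }0<\psi\le1/4.\label{ps2}
\end{align}

Let $\tau$ be the first time at which $z$ meets $\partial D$. Letting $\eps\to0$ in (\ref{ps1}), we see that $e^{-Nt}\psi(z_t)^{1/2}$ is a supermartingale. So $z$ stays in $\partial D$ after $\tau$. It\^o's formula and (D2) show that its expected quadratic variation after $\tau$ is at most $1/\Lambda$, for every $\Lambda$. Thus $z$ is constant after $\tau$, and $P_\tau=E[P_T|\cF_\tau]\in\C\,\nu(z_\tau)$. It suffices to derive a contradiction from $\mathbb P(P_\tau\ne0)>0$.

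A scalar conformal local martingale is a time-changed planar Brownian motion, so it does not reach $0$ from a nonzero value. Apply this from each rational time until $z$ leaves $U$. For each holomorphic polynomial $\Pi$ we obtain, almost surely,
\begin{equation}\label{polar}
z([t_1,t_2])\subset U\ \text{ and }\ \Pi(X_{t_1})\ne0\quad\Longrightarrow\quad\Pi(X_{t_2})\neq0.
\end{equation}

Let $\cK\subset\bar D$ be the smallest closed set such that, almost surely, $z_t\in\cK$ for all $t\le\tau$ with $P_t\ne0$. It exists by second countability. By minimality and continuity of paths, for each neighborhood $O$ of a point of $\cK$ there is a deterministic $t_0$ with
\begin{equation}\label{visit}
\mathbb P(t_0<\tau,\ z_{t_0}\in O,\ P_{t_0}\neq0)>0.
\end{equation}
The compact set $Z=\cK\cap\partial D$ is nonempty. Take $a$ and $S$ from (D3). Let $B_R$ be the ball of radius $R$ about $a$. We only use $R$ so small that $\bar B_R\cap\bar D\subset U$ and $Z\cap\bar B_R\subset S$.

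The following maximum principle holds on $\cK$. \emph{Let $\Phi\in C(\bar B_R\cap\bar D)$ be plurisubharmonic in $B_R\cap D\cap\{\Phi>0\}$. If $\Phi\le0$ on $\cK\cap\partial(B_R\cap D)$, then $\Phi\le0$ on $\cK\cap B_R$.} Otherwise, use (\ref{visit}) with $O=B_R\cap D\cap\{\Phi>0\}$, and follow $z$ from $t_0$ until it leaves $B_R\cap D$. By (\ref{polar}) the exit point is in $\cK$. So the bounded submartingale $\Phi^+(z_t)$ starts positive and ends at zero, which is impossible.

\medskip
\emph{Step 2: Near $a$, the set $\cK\cap D$ lies in a strictly pseudoconvex domain.} Let $\Theta=\operatorname{dist}(\cdot,S)^2$, which is smooth near $a$. Its complex Hessian at $a$ is nonnegative, with kernel $T_aS\cap iT_aS$. By (D3) and pseudoconvexity, for every $\eps>0$ the complex Hessian of $\eps\Theta-\psi$ is positive on the complex tangent space of $\partial D$ at $a$. So, for a large constant $A_\eps$,
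$$\rho_\eps=\eps\Theta-\psi+A_\eps\psi^2$$
is strictly plurisubharmonic near $a$. We claim that
\begin{equation}\label{parab}
\Theta\le N\psi\quad\text{on }\cK\text{ near }a.
\end{equation}

There is $c>0$ such that, for all small $R$,
$$(\rho_1)_{v\bar v}\ge2c|v|^2,\qquad\Theta-\psi\le\rho_1\le\Theta\le R^2\qquad\text{on }\bar B_R\cap\bar D.$$
For $y\in\cK\cap B_{R/2}$ consider
$$\Phi=\rho_1-c|z-y|^2-C\omega,$$
where $C>0$ and $\omega$ is either $\psi^{7/8}$ or $\psi-\psi^{3/2}$. We have $\Phi\le0$ on $Z\cap\bar B_R$. We also have $\Phi\le0$ on $\cK\cap\partial B_R$, provided that
\begin{equation}\label{edge}
C\omega\ge R^2\quad\text{on }\Sigma_R:=\cK\cap\partial B_R\cap\{\Theta\ge cR^2/4\}.
\end{equation}

First take $\omega=\psi^{7/8}$. Since $\Sigma_R$ is a compact subset of $D$, (\ref{edge}) holds for some $C$. On $\{\Phi>0\}$ we have $C\omega\le R^2$, so (\ref{ps1}) gives $\Phi_{v\bar v}\ge(c-NR^2)|v|^2$ there, with $N$ independent of $C$. Fix a small $R$. The maximum principle gives $\Phi(y)\le0$, and hence
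$$\Theta\le N\psi^{7/8}\quad\text{on }\cK\text{ near }a.$$

Now take $\omega=\psi-\psi^{3/2}\ge\psi/2$ and a new, smaller $R$. The last inequality gives $\psi\ge R^{16/7}/N$ on $\Sigma_R$. So (\ref{edge}) holds with $C=NR^{-2/7}$, where $N$ is independent of $R$. Since $\psi\le NR$ on $B_R$, (\ref{ps2}) gives
$$\Phi_{v\bar v}\ge\big(c-NR^{1/2-2/7}\big)|v|^2\ge0$$
for small $R$. The maximum principle now proves (\ref{parab}).

By (\ref{parab}), we can fix $\eps$, and then a ball $B=B_R$, so that $\rho=\rho_\eps$ satisfies the hypotheses of Lemma \ref{curv} and
\begin{equation}\label{inside}
\rho\le-\psi/2\ \text{ on }\cK\cap\bar B,\qquad\rho=0,\quad\rho_z=-\psi_z\ \text{ on }Z\cap\bar B.
\end{equation}
Since $a\neq0$, we may also assume that some coordinate $z^l$ has no zero on $\bar B$.

\medskip
\emph{Step 3: The contradiction.} For a small $c'>0$ the function $\Psi=\rho-c'|z-a|^2$ is plurisubharmonic in $B$. It vanishes at $a$ and is at most $-c'R^2$ on $\cK\cap\partial B$. Take $t_0$ from (\ref{visit}) with $O=B\cap\{\Psi>-c'R^2\}$. On the event in (\ref{visit}), the next exit point from $B\cap D$ is in $\cK$. As $\Psi(z_t)$ is a submartingale until then, this point cannot lie on $\partial B$ almost surely. So the event
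$$\Omega_1=\{t_0<\tau,\ P_{t_0}\ne0,\ z([t_0,\tau])\subset B\}$$
has positive probability.

Let $P^l$ be the $l$-th row of $P$, and put $p=P^l/z^l$ when $z\in B$. The entries of $z^lP-zP^l$ are holomorphic polynomials in $X$ that vanish at time $\tau$. By (\ref{polar}), on $\Omega_1$ we have $P=zp$ and $p\ne0$ throughout $[t_0,\tau]$. Moreover $p_\tau\in\C\,\psi_z(z_\tau)$.

Let $\theta$ be the infimum of the times $t\ge t_0$ at which one of the conditions
$$z_t\in B\cap D,\qquad P_t\neq0,\qquad P_t=z_tp_t$$
fails. This is a stopping time, and $\theta=\tau$ on $\Omega_1$. On $[t_0,\theta)$ we have $\rho(z_t)<0$ by (\ref{inside}). On the same interval, (ii) shows that $(z,p)$ is a conformal local martingale with $p\,dz=0$. So the density of its Hermitian covariation matrix has range in $\{(v,\dot p):pv=0\}$. By Lemma \ref{curv}(b),
$$\log H(z_t,p_t)+N|z_t|^2,\qquad t_0\le t<\theta,$$
is the sum of a continuous local martingale and an increasing process.

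By Lemma \ref{curv}(a) and (\ref{inside}), this sum tends to $-\infty$ on $\Omega_1$ as $t\uparrow\theta$. Then so does the local martingale. But a continuous real local martingale is a time-changed Brownian motion, and it tends to $-\infty$ with probability zero. This is the required contradiction.
\end{proof}

We return to the martingales $P$ defined before Lemma \ref{fred}.

\begin{lemma}\label{compact}
Let $K\subset D$ be compact, $1<s<2$ and $\eps>0$. There are $\delta_1>0$ and $N$ such that, for every $\delta$-process with $\delta\le\delta_1$, every $\lambda$ and every $t$,
$$1_K(z_t)|P_t|^s\le E\big[\eps|P_\tau|^s+N\Delta_\tau^s\,\big|\,\cF_t\big]\quad\text{a.s.}$$
\end{lemma}

\begin{proof}
Suppose not. Then for each $j$ the inequality with $N=j$ fails on an event in $\cF_{t_j}$ of positive probability, for some $t_j$ and some $\delta\le1/j$. Condition on this event, restart time at $t_j$, and divide $P$ by $|P_{t_j}|$. Dropping the index $j$, we obtain martingales $(z,P)$ with
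$$z_0\in K,\quad|P_0|=1,\quad\psi(z_\tau)\le1/j,\quad P_\tau\in\mathbb R\,\nu(z_\tau),$$
$$E|P_\tau|^s\le1/\eps,\qquad E\Delta_\tau^s\le1/j.$$

Put $T=\tau+\int_0^\tau\Gamma^2dt$. The inequalities of Burkholder-Davis-Gundy and Doob bound $ET^{s/2}$ uniformly in $j$. Change time so that $X=(z,P)$ has total quadratic variation $t\wedge T$. All brackets of the components of $X$ and $\bar X$ are then $1$-Lipschitz in $t$. So the joint laws of $X$, of these brackets and of $T$ are tight for locally uniform convergence.

By Skorokhod's theorem we may assume that a subsequence converges almost surely. The fourth moments of $X_t$ are bounded for each $t$. Hence the limit is a martingale, and its brackets are the limits of the brackets. It is constant after $T<\infty$ and bounded in $L^s$. It satisfies condition (i) of Lemma \ref{vanish}, and $|P_0|=1$.

To check (ii), let $b=(\delta_0-\psi)^+$. Before passing to the limit, $[z^i,z^k]=0$, and every term in the other brackets $[X^i,X^k]$ contains a factor $\kappa$. Therefore
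$$\int b(z)\,\big|d[X^i,X^k]\big|\le N\Delta_\tau T^{1/2},$$
$$\int b(z)\,(z^\dagger P)_i\,\overline{(z^\dagger P)_k}\,d[z^i,\bar z^k]\le N\Delta_\tau^2.$$
Both right-hand sides tend to zero in probability. The integrands converge locally uniformly, and so do the brackets, which are uniformly Lipschitz. Since $b>0$ on $U$, the limit satisfies (ii). This contradicts Lemma \ref{vanish}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{RH}]
Take $K$ from Lemma \ref{fred}, fix $s\in(1,r)$, and let $N_\eps$ be the constant of Lemma \ref{compact}. Then $1_K(z_t)|P_t|^r\le X_t$, where
$$X_t=\sup_{t'\le t}\Big(E\big[\eps|P_\tau|^s+N_\eps\Delta_\tau^s\,\big|\,\cF_{t'}\big]\Big)^{r/s}.$$
Since $z_0\in K$, Lemma \ref{fred}, (\ref{incr}) and Doob's inequality give
$$E|P_\tau|^r\le N(E\Delta_\tau^r+EX_\tau)\le N\eps^{r/s}E|P_\tau|^r+N'_\eps E\Delta_\tau^r.$$
Fix $\eps$ with $N\eps^{r/s}\le1/2$; this also fixes $\delta_1$. As $|P_\tau|\ge c|\lambda|$, we obtain (\ref{goal}).

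By (\ref{goal}), the real linear functional
$$\chi\,(\kappa,-z^\dagger P\sigma)\longmapsto E[\lambda Y]$$
is well defined on a subspace of $\cH^r$, with norm at most $N\|Y\|_{L^q}$. The dual of $\cH^r$ is $\cH^q$, with an equivalent norm. Indeed, martingale representation and the Burkholder-Davis-Gundy inequalities reduce this to the duality of $L^r$ and $L^q$. By the Hahn-Banach theorem, the functional is given by the right-hand side of (\ref{adj}) for some $\beta,\pi$ with the required bound. We may replace them by $\chi\beta,\chi\pi$. Then (\ref{adj}) gives $E[\lambda\psi_{(M_\tau z_\tau)}(z_\tau)]=E[\lambda Y]$ for every bounded $\lambda$, which proves the theorem.
\end{proof}

\section{Interior $C^{1,1}$ regularity for the Dirichlet problem}

\subsection{Statement of the theorem}

\begin{theorem}\label{dirichlet}
Let $D\subset\Cd$ be a bounded pseudoconvex domain with $C^\infty$ boundary of finite type. Let $g\in C^{1,1}(\partial D)$ and $0\le f\in C^{1,1}(\bar D)$. If $d\ge3$, assume that $f=0$ near $\partial D$. Then the solution $u$ of (\ref{CMA}) belongs to $C^{1,1}_{loc}(D)$. For each compact $K\subset D$ and a.e. $z\in K$,
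$$|u_{(\xi)(\xi)}|\le N\big(|f|_{1,1,D}+|g|_{1,1,\partial D}\big)|\xi|^2,\quad\forall\xi\in\Cd.$$
The constant $N$ depends only on $D$, $K$ and, if $d\ge3$, on the distance from $\operatorname{supp}f$ to $\partial D$.
\end{theorem}

\begin{remark}
The extra assumption for $d\ge3$ is used only in (\ref{payoff}). The function $|\det\sigma|^{2/d}$ is semiconvex when $d=2$, but not when $d\ge3$.
\end{remark}

\subsection{Proof of Theorem \ref{dirichlet}}
Put
$$\ell(z,\sigma)=d\cdot f(z)\,|\det\sigma|^{2/d}.$$
We need the following form of Gaveau's representation \cite{Ga}, whose short proof we include.

\begin{lemma}\label{rep}
Let $\Omega$ be a bounded open set, let $u\in C(\bar\Omega)$ be plurisubharmonic, and let $0\le f\in C(\bar\Omega)$.
\begin{itemize}
\item[(a)] Suppose that $\det(u_{z\bar z})\ge f^d$, and that $z_t=z_0+\int_0^t\sigma\,dW$ stays in a compact subset of $\Omega$. Then $u(z_t)-\int_0^t\ell(z,\sigma)ds$ is a submartingale.
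\item[(b)] Suppose that $\det(u_{z\bar z})=f^d$. For $z_0\in\Omega$ and $\eps>0$ there are $\sigma$ and a stopping time $\tau$ such that $|\sigma_t|=1_{t<\tau}$, $z_t\in\bar\Omega$, $z_\tau\in\partial\Omega$ and
$$E\Big[u(z_\tau)-\int_0^\tau\ell(z,\sigma)dt\Big]\le u(z_0)+\eps.$$
\end{itemize}
\end{lemma}

\begin{proof}
The inequality $\det(u_{z\bar z})\ge f^d$ is preserved when $u$ and $f$ are mollified; see \cite[Section 5]{BT} or \cite[Section 3]{B1}. So (a) follows from It\^o's formula and the arithmetic-geometric mean inequality.

For (b), first take a ball $B\Subset\Omega$. Approximate $u|_{\partial B}$ uniformly by smooth data, and $f$ by a smooth $\tilde f>0$. By \cite{CKNS} the corresponding solution $v$ is smooth on $\bar B$, and by the comparison principle it is uniformly close to $u$. Write $v_{\xi\bar\xi}=\xi^*A(z)\xi$ and set $\sigma(z)=A^{-1/2}/|A^{-1/2}|$. Along the strong solution of $dz=\sigma(z)dW$, the drift of $v$ is exactly $d\cdot\tilde f|\det\sigma|^{2/d}$. This proves (b) for $B$, with one function $\sigma(z)$ for all starting points.

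Now let $x_i$ be dense in $\Omega$, and let $B_i$ be the ball about $x_i$ of radius $R_i=\frac12\operatorname{dist}(x_i,\partial\Omega)$. At the $k$-th step choose the first $i$ such that the current position is within $R_i/2$ of $x_i$. Run the above diffusion, with error $\eps2^{-k}$, until it leaves $B_i$. The total time $\tau$ has finite expectation, and the resulting bounded martingale converges. Each step moves it by at least one fifth of its distance to $\partial\Omega$, so $z_\tau\in\partial\Omega$. Summing the errors proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Extend $g$ to $\Cd$. By homogeneity we may assume that the $C^{1,1}$ norms of $f$ and $g$ are at most $1$. Put the origin at any point of $D$. Choose $\delta_0$ as in Section 2, with $K\subset D_{\delta_0}$ and, if $d\ge3$, with $f=0$ on $U$. Let $\delta$ be so small that Theorem \ref{RH} applies with $q=800$ and with $q=200$. Below, $N$ is independent of $\delta$, while $N_\delta$ may depend on it. Neither depends on the process or on the parameter $h$.

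\medskip
\emph{Step 1: Approximation.} Let $u_\delta$ solve (\ref{CMA}) in $D_\delta$ with boundary values $g$. By the comparison principle,
$$|u_\delta-u|\le\max_{\partial D_\delta}|u-g|\to0\quad\text{as }\delta\to0.$$
Put $\varrho=\delta^\eta-\psi^\eta$. By (D1), for a large $\Lambda=\Lambda(\delta)$, the function $g+\Lambda\varrho$ is a subsolution in $D_{\delta/2}$ and $-g+\Lambda\varrho$ is plurisubharmonic there. Hence $g+\Lambda\varrho\le u_\delta\le g-\Lambda\varrho$ in $D_\delta$.

Extend $u_\delta$ by $g+\Lambda\varrho$ outside $D_\delta$. The extension is a subsolution in $D_{\delta/2}$, being the uniform limit of the subsolutions obtained in the same way from $\max(u_\delta-\eps,g+\Lambda\varrho)$. It satisfies
\begin{equation}\label{upper}
u_\delta\le g+N_\delta|\psi-\delta|\quad\text{in }D_{\delta/2}.
\end{equation}

\medskip
\emph{Step 2: Perturbation of a $\delta$-process.} Let $z_t$ be any $\delta$-process, and let $A$ be a constant matrix with $|A|\le1$. Write $\beta z$ for the matrix with columns $\beta^kz$. Given $\beta_i,\pi_i$ for $i=1,2$, define
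\begin{align*}
M_1&=A+\int_0^t\beta_1^k\,dW^k-\int_0^t\sigma\pi_1z^\dagger ds,\\
M_2&=\int_0^t\beta_2^k\,dW^k-\int_0^t(\sigma\pi_2+\sigma_1\pi_1)z^\dagger ds,
\end{align*}
where
$$\sigma_i=M_i\sigma+\beta_iz,\qquad\xi_i=M_iz,\qquad m_i=2\re\int_0^t\pi_i^*\,dW.$$
We apply Theorem \ref{RH} twice, so that at time $\tau$
\begin{equation}\label{tangent}
\psi_{(\xi_1)}=0,\qquad\psi_{(\xi_2)}+\tfrac12\psi_{(\xi_1)(\xi_1)}=0.
\end{equation}
The first application has $q=800$ and the bounded datum $Y=-\psi_{(Az_\tau)}$. Since $\tau$ has all moments, it bounds $\sup|M_1|$ and $(\int|\sigma_1|^2dt)^{1/2}$ in $L^{400}$. The datum of the second application is therefore bounded in $L^{200}$, and we take $q=200$. It follows that the continuous increasing process
$$R_t=1+t\wedge\tau+\sum_{i=1}^2\Big[\sup_{s\le t}(|M_i|+|m_i|)+\Big(\int_0^t(|\sigma_i|^2+|\pi_i|^2)ds\Big)^{1/2}\Big]$$
satisfies $ER_\tau^{100}\le N$.

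For small real $h\ne0$ let
$$\theta=\tau\wedge\inf\{t:R_t\ge|h|^{-1/10}\}.$$
This bounded stopping time is the same for $h$ and $-h$, and
\begin{equation}\label{bad}
\mathbb P(\theta<\tau)\le N|h|^{10}.
\end{equation}
Put $\pi=h\pi_1+h^2\pi_2$. On $[0,\theta]$ define $M_3$ by the linear ordinary differential equation
$$\dot M_3=-\big[M_3\sigma\pi+h^3(\sigma_1\pi_2+\sigma_2\pi_1)+h^4\sigma_2\pi_2\big]z^\dagger,\qquad M_3(0)=0.$$
The vector $z^\dagger$ is bounded on $U$, and $\int_0^\theta|\pi|dt\le1$. So Gronwall's inequality gives $|M_3|\le N|h|^3R^2$. Set
$$M=hM_1+h^2M_2+M_3,\qquad\tilde z=z+Mz,\qquad\tilde\sigma=\sigma+h\sigma_1+h^2\sigma_2+M_3\sigma.$$
By construction the drift of $M$ is $-\tilde\sigma\pi z^\dagger$. The brackets of $M$ with $z$ vanish, and $z^\dagger z=1$. Hence
\begin{equation}\label{pert}
d\tilde z=\tilde\sigma(dW-\pi\,dt),\qquad\tilde z_0=z_0+hAz_0.
\end{equation}
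On $[0,\theta]$ we have $|M|\le N|h|^{9/10}$, so for small $h$ the process $\tilde z$ stays in a fixed compact subset of $D_{\delta/2}$. Taylor's formula and (\ref{tangent}) give
\begin{equation}\label{land}
|\psi(\tilde z_\tau)-\delta|\le N|h|^3R_\tau^3\le N|h|^{5/2}\quad\text{on }\{\theta=\tau\}.
\end{equation}

By Girsanov's theorem, $W-\int\pi\,dt$ is a complex Wiener process up to time $\theta$ under the measure $\cE_\theta\,d\mathbb P$, where
$$\cE_t=\exp\Big(hm_1+h^2m_2-\int_0^t|\pi|^2ds\Big).$$
On $[0,\theta]$ this density is bounded by $N$, and
\begin{equation}\label{dens}
|\cE_t-1-hm_1(t)|\le Nh^2\,\Xi_t,
\end{equation}
where
$$\Xi_t=\sup_{s\le t}(m_1^2+|m_2|)+\int_0^t(|\pi_1|^2+|\pi_2|^2)ds\le NR_t^2.$$

\medskip
\emph{Step 3: The running payoff.} We claim that for $t<\theta$,
\begin{equation}\label{payoff}
\ell(\tilde z,\tilde\sigma)\ge\ell(z,\sigma)+h\ell_1-Nh^2R^2(1+|\sigma_1|^2+|\sigma_2|^2),
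\end{equation}
where $\ell_1$ does not involve $h$ and $|\ell_1|\le NR(1+|\sigma_1|)$.

Let $d=2$. Choose a measurable $\alpha$ with $|\alpha|=1$ and $\alpha\det\sigma=|\det\sigma|$. Then
$$\ell(\tilde z,\tilde\sigma)\ge2f(\tilde z)\re(\alpha\det\tilde\sigma),$$
with equality for $h=0$. The determinant is a quadratic form, $|M_3|\le Nh^2$, and $f(\tilde z)=f+hf_{(\xi_1)}+O(h^2R^2)$. Multiplying out gives (\ref{payoff}).

Let $d\ge3$. If $z_t\in U$, then $\ell(z,\sigma)=0\le\ell(\tilde z,\tilde\sigma)$, and we take $\ell_1=0$. If $z_t\notin U$, then $\beta_1=\beta_2=0$, so $\tilde\sigma=(I+M)\sigma$. In this case (\ref{payoff}) follows by expanding $f(z+Mz)|\det(I+M)|^{2/d}$, which is a $C^{1,1}$ function of $M$ near $0$. The claim is proved.

Integrate (\ref{payoff}), and use (\ref{dens}) together with $g(\tilde z)=g+hg_{(\xi_1)}+O(h^2R^2)$. We obtain
\begin{equation}\label{expand}
\cE_\theta\Big[g(\tilde z_\theta)-\int_0^\theta\ell(\tilde z,\tilde\sigma)dt\Big]\le g(z_\theta)-\int_0^\theta\ell(z,\sigma)dt+h\Upsilon+Nh^2R_\tau^4,
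\end{equation}
where the integrable random variable $\Upsilon$ is the same for $h$ and $-h$.

\medskip
\emph{Step 4: The second derivative estimate.} Fix $z_0\in D_{\delta_0}$ and a small $h>0$. Take the $\delta$-process given by Lemma \ref{rep}(b) for $u_\delta$, with $\eps=h^3$. By (\ref{pert}) and Lemma \ref{rep}(a) under the new measure,
$$u_\delta(z_0+hAz_0)\le E\,\cE_\theta\Big[u_\delta(\tilde z_\theta)-\int_0^\theta\ell(\tilde z,\tilde\sigma)dt\Big].$$
By (\ref{upper}), (\ref{bad}) and (\ref{land}), replacing $u_\delta(\tilde z_\theta)$ by $g(\tilde z_\theta)$ costs at most $N_\delta h^{5/2}$. Apply (\ref{expand}) and add the same inequality for $-h$, so that $\Upsilon$ cancels. By (\ref{bad}), replacing $\theta$ by $\tau$ then costs at most $Nh^{10}$. Our choice of the process gives
\begin{equation}\label{second}
u_\delta(z_0+hAz_0)+u_\delta(z_0-hAz_0)-2u_\delta(z_0)\le Nh^2+N_\delta h^{5/2}.
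\end{equation}

For $z_0\ne0$ and a unit vector $\xi$, take $A=\xi z_0^*/|z_0|$. Then (\ref{second}) shows that the upper symmetric second derivative of $u_\delta$ at $z_0$ in the direction $\xi$ is at most $N/|z_0|^2$. By Schwarz's theorem, a continuous function of one variable with everywhere nonpositive upper symmetric second derivative is concave. Hence
$$(u_\delta)_{(\xi)(\xi)}\le N/|z|^2\quad\text{in }D_{\delta_0}\setminus\{0\}$$
in the sense of distributions. Letting $\delta\to0$ gives the same bound for $u$. Plurisubharmonicity gives the lower bound $u_{(\xi)(\xi)}\ge-u_{(i\xi)(i\xi)}\ge-N/|z|^2$. Using two different points of $D$ as the origin completes the proof.
\end{proof}

\section{Interior $C^{1,1}$ regularity of the pluricomplex Green function}

\subsection{Statement of the theorem}
Recall that $G$ is the supremum of the negative plurisubharmonic functions on $D$ that are at most $\log|z-w|+O(1)$ near $w$.

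\begin{theorem}\label{green}
Let $D\subset\Cd$ be a bounded pseudoconvex domain with $C^\infty$ boundary of finite type, and let $G$ be its pluricomplex Green function with pole at $w\in D$. Then $G\in C^{1,1}_{loc}(D\setminus\{w\})$. For each compact $K\subset D$ and a.e. $z\in K$,
\begin{equation}\label{greenest}
|G_{(\xi)(\xi)}|\le\frac{N|\xi|^2}{|z-w|^2},\quad\forall\xi\in\Cd,
\end{equation}
where $N=N(D,K,w)$.
\end{theorem}

\begin{remark}
The ball shows that the power in (\ref{greenest}) is optimal. By \cite{Zw}, the logarithm of the Azukawa metric at $w$ is the limit of $G(w+t\xi)-\log|t|$ as $t\to0$. By (\ref{greenest}), these functions of $\xi$ are bounded in $C^{1,1}$ on compact subsets of $\Cd\setminus\{0\}$. So the Azukawa indicatrices of $D$ have $C^{1,1}$ boundary.
\end{remark}

\subsection{Proof of Theorem \ref{green}}
We use the perturbation from Step 2 of the previous proof. It has the form $z\mapsto(I+M)z$, so it fixes the pole. In addition, the density $\cE$ changes only while the process is near the boundary.

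\begin{proof}
Assume that $w=0$, and choose $\delta_0$ and $\delta$ as before. Let $G_\delta$ be the Green function of $D_\delta$. By \cite{De}, it is continuous on $\bar D_\delta\setminus\{0\}$ and solves (\ref{Green}) in $D_\delta$. The functions $G_\delta$ decrease to $G$ as $\delta\downarrow0$. Since $\log(|z|/\operatorname{diam}D)\le G_\delta\le0$, we have
\begin{equation}\label{collar}
|G_\delta|\le N\quad\text{on }\bar U\cap\bar D_\delta.
\end{equation}
For large $\Lambda$, the comparison principle gives $G_\delta\ge\Lambda\varrho$ on $D_\delta\setminus D_{\delta_0}$. So the extension of $G_\delta$ by $\Lambda\varrho$ is plurisubharmonic in $D_{\delta/2}$. It satisfies there
\begin{equation}\label{gb}
G_\delta\le N_\delta|\psi-\delta|,\qquad\big|G_\delta-\log|z|\big|\le N_\delta.
\end{equation}

Fix $z_0\in D_{\delta_0}\setminus\{0\}$ and a small $h>0$. Apply Lemma \ref{rep}(b) in $D_\delta\setminus\{|z|\le\eps\}$, where $\eps<|z_0|$ is small. We get a process and a stopping time $\tau'$ with
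$$G_\delta(z_0)\le EG_\delta(z_{\tau'})\le G_\delta(z_0)+h^3.$$
If $|z_{\tau'}|=\eps$, continue with $\sigma=I/\sqrt d$ until the time $\tau$ at which the process meets $\partial D_\delta$. Otherwise put $\tau=\tau'$. This gives a $\delta$-process. By (\ref{gb}),
$$G_\delta(z_0)\le(\log\eps+N_\delta)\,\mathbb P(\tau'<\tau),$$
so we can choose $\eps$ in advance to ensure $\mathbb P(\tau'<\tau)\le h^3$.

Perturb this process with parameters $\pm h$. Denote the resulting processes and densities by $\tilde z^\pm$ and $\cE^\pm$, and put $\theta'=\theta\wedge\tau'$. Up to time $\theta'$ we have $|z|/2\le|\tilde z^\pm|\le2|z|$. So (\ref{gb}) and (\ref{land}) give
$$G_\delta(\tilde z^\pm_{\theta'})\le G_\delta(z_{\theta'})+N_\delta\big(h^{5/2}+1_{\theta'<\tau}\big).$$
Also $\mathbb P(\theta'<\tau)\le Nh^3$ by (\ref{bad}). Lemma \ref{rep}(a) and (\ref{dens}) now yield
\begin{align*}
\sum_\pm G_\delta(z_0\pm hAz_0)&\le E\big[(\cE^+_{\theta'}+\cE^-_{\theta'})G_\delta(z_{\theta'})\big]+N_\delta h^{5/2}\\
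&\le2EG_\delta(z_{\theta'})+Nh^2E\big[\Xi_{\theta'}|G_\delta(z_{\theta'})|\big]+N_\delta h^{5/2}.
\end{align*}

Up to time $\tau'$, the process $G_\delta(z_t)$ is a bounded nonpositive submartingale. In particular $EG_\delta(z_{\theta'})\le G_\delta(z_0)+h^3$. The continuous increasing process $\Xi$ starts at zero and is constant on time intervals on which $z_t\notin\bar U$. Hence, by (\ref{collar}),
\begin{align*}
E\big[\Xi_{\theta'}|G_\delta(z_{\theta'})|\big]&=E\int_0^{\theta'}E\big[|G_\delta(z_{\theta'})|\,\big|\,\cF_t\big]\,d\Xi_t\\
&\le E\int_0^{\theta'}|G_\delta(z_t)|\,d\Xi_t\le NE\,\Xi_\tau\le N.
\end{align*}
Thus (\ref{second}) holds for $G_\delta$, with $N$ independent of $\delta$ and of $z_0\in D_{\delta_0}\setminus\{0\}$. The argument following (\ref{second}) gives (\ref{greenest}).
\end{proof}

\end{document}
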